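# The cube-root complexity of quasi-self-concordant optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Adil, Bullins and Sachdeva minimize a sum of $m$ univariate $M$-quasi-self-concordant losses under linear constraints with $\tilde O(m^{1/3}MR)$ linear system solves, where $R$ is an $\ell_\infty$ radius. The best bound available from other work is $\tilde O(d^{1/3}(MR)^{2/3})$, where $d\le m$ is the dimension. We give a randomized algorithm with $\tilde O((dMR)^{1/3})$ solves and a deterministic one with $\tilde O((mMR)^{1/3})$ solves. For $(1+\varepsilon)$-approximate $\ell_\infty$ regression, this improves $\tilde O(d^{1/3}\varepsilon^{-2/3})$ to $\tilde O((d/\varepsilon)^{1/3})$. We also prove that, for $\log m\lesssim MR\le\sqrt m$, our deterministic bound is optimal up to logarithmic factors among deterministic algorithms that access the constraints through weighted least-squares solves.

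## 1. Introduction

### 1.1 Problem and model

A convex $C^3$ function $f:\mathbb R\to\mathbb R$ is *$M$-quasi-self-concordant* ($M$-q.s.c.) if $|f'''|\le Mf''$. Let $f_1,\dots,f_m$ be $M$-q.s.c., and let $L\subseteq\mathbb R^m$ be a subspace of dimension at most $d$, where $1\le d\le m$. We consider
$$\min_{x\in L}F(x),\qquad F(x)=\sum_{i=1}^m f_i(x_i).$$

The algorithm knows $m$, $d$ and the $f_i$. It accesses $L$ only through *solves*. A solve takes a positive diagonal matrix $W$ and a vector $z\in\mathbb R^m$, and returns
$$\Pi_Wz=\arg\min_{x\in L}\|x-z\|_W,\qquad \|h\|_W^2=h^\top Wh.$$

The problem in [ABS] is $\min_{Ay=b}\sum_i f((Py)_i)$, with a feasible starting point $y^0$. This is the case $L=P\ker A$ and $f_i(u)=f((Py^0)_i+u)$. A solve is then the weighted least-squares problem $\min_{Ah=0}\|Ph-z\|_W$, which is one linear system. Our output is a linear combination of the answers to solves, so the corresponding $y$ is also available. If $\|Py^0\|_\infty,\|Py^*\|_\infty\le R$, then the minimizer in our formulation has $\ell_\infty$ norm at most $2R$.

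### 1.2 Previous results

The table gives numbers of solves, up to logarithmic factors. Here $R$ bounds the $\ell_\infty$ norm of a minimizer.

| Source | q.s.c. minimization | $(1+\varepsilon)$-approximate $\ell_\infty$ regression |
|---|---|---|
| Adil, Bullins, Sachdeva [ABS] | $m^{1/3}MR$ | $m^{1/3}\varepsilon^{-5/3}$ |
| Carmon et al. [CJ+] | $m^{1/3}(MR)^{2/3}$ (smooth losses) | $m^{1/3}\varepsilon^{-2/3}$ |
| Jambulapati, Liu, Sidford [JLS] | $d^{1/3}(MR)^{2/3}$ (implicit, smooth losses) | $d^{1/3}\varepsilon^{-2/3}$ |
| Ene, Nguyen, Vladu [ENV] | $d^{1/3}MR$ | $d^{1/3}\varepsilon^{-1}+\varepsilon^{-2}$ |
| Lee, Sidford [LS] | — | $d^{1/2}$ |
| **This paper** | $(dMR)^{1/3}$ | $(d/\varepsilon)^{1/3}$ |

The exponent $1/3$ on the dimension goes back to the width reduction of Christiano et al. [CK+]. The bound in [CJ+] is stated as $(MR_2)^{2/3}$, for the Euclidean radius $R_2\le\sqrt m R$. The q.s.c. entry for [JLS] comes from running [CJ+] in their Lewis-weight norm, as they do for $\ell_\infty$ regression. Manoj and Patel [MP] describe $d^{1/3}\varepsilon^{-2/3}$ as the state of the art in 2026.

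### 1.3 New results

**Theorem 1.** Suppose we are given $R\ge 1/M$, a bound $\Gamma\ge F(0)-\inf_L F$, and $0<\varepsilon\le\Gamma$. A point $x\in L$ with
$$F(x)\le\min\{F(z):z\in L,\ \|z\|_\infty\le R\}+\varepsilon$$
can be computed

- (a) deterministically, with $\tilde O((mMR)^{1/3})$ solves;
- (b) with probability at least $1-\delta$, with $\tilde O((dMR)^{1/3})$ solves.

Here $\tilde O$ hides a polynomial in $\log N$, where $N=2mMR\,\Gamma/\varepsilon$, and in (b) also in $\log(1/\delta)$.

We assume neither smoothness nor strong convexity. We also drop the monotonicity assumption on $f''$ made in [ABS]. For example, constrained logistic regression takes $\tilde O((dR)^{1/3})$ solves.

The work between solves is coordinatewise. Each solve is accompanied by $\tilde O(m)$ scalar operations: arithmetic, evaluations of elementary functions and of $f_i,f_i',f_i''$, and root-finding for explicit monotone univariate functions. We treat these operations and the solves as exact.

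**Corollary 2.** Given $b\in\mathbb R^m$ and $\varepsilon\in(0,1)$, a $(1+\varepsilon)$-approximate solution of $\min_{x\in L}\|b-x\|_\infty$ can be computed with probability at least $1-\delta$ using $\tilde O((d/\varepsilon)^{1/3})$ solves. It can be computed deterministically using $\tilde O((m/\varepsilon)^{1/3})$ solves. The hidden factors are polynomial in $\log(2m/\varepsilon)$ and $\log(1/\delta)$.

This improves on $\min\{d^{1/3}\varepsilon^{-2/3},d^{1/2}\}$ by a polynomial factor whenever $\varepsilon=d^{-c}$ with $0<c<1/2$. At $\varepsilon=d^{-1/4}$, both earlier bounds equal $d^{1/2}$, and ours is $d^{5/12}$.

**Theorem 3.** In the model of Section 1.1, with $d=m\ge 2$, every deterministic algorithm needs in the worst case

- (a) $\Omega\big(\min\{(mMR/\log m)^{1/3},\sqrt m\}\big)$ solves for the task of Theorem 1, if $MR\ge 8\log(8m)$. This holds with $\Gamma/\varepsilon=4m$, and with all $f_i$ equal to one function for which $\{F\le F(0)\}\subseteq[-R,R]^m$.
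- (b) $\Omega\big(\min\{(m/\varepsilon)^{1/3},\sqrt m\}\big)$ solves for the task of Corollary 2, if $\varepsilon\le1/6$.

Thus the deterministic complexities are $\tilde\Theta((mMR)^{1/3})$ for $8\log(8m)\le MR\le\sqrt m$, and $\tilde\Theta((m/\varepsilon)^{1/3})$ for $m^{-1/2}\le\varepsilon\le1/6$. The lower bound allows arbitrary weights and unlimited computation between solves. It does not cover randomized algorithms, or algorithms that inspect a basis of $L$.

### 1.4 Approach and credits

Take $M=1$. Ball acceleration [CJ+] costs $\tilde O(D^{2/3})$ solves, where $D$ is the diameter of a sublevel set in a Euclidean norm on whose unit balls the Hessian is stable. The standard norm gives $D^2\approx mR^2$.

We smooth each loss at its own scale $r_i\ge1$. The scales come from a convex program that rewards large scales logarithmically. Its optimality conditions imply
$$\sum_i |z_i-z_i'|/r_i=O(m)$$
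for all $z,z'$ in the current sublevel set. Each term is $\tilde O(R)$, so the sum of the squares is $\tilde O(mR)$. We solve the program that chooses the scales by ball acceleration, using the previous scales.

This $\ell_1$ bound is an analogue, for general convex losses, of a classical property of analytic centers. The use of leverage scores to replace $m$ by $d$ follows [LS, JLS]. Lemma 5 is a version of the result of [CJ+], proved here with the momentum damping of [CH+].

The lower bound uses a resisting oracle in the sense of [NY], together with the row reweighting of [CL+]. Related lower bounds for matrix–vector queries appear in [KS].

## 2. Preliminaries

Write $F^*=\min_LF$ and $K(\Delta)=\{x\in L:F(x)\le F^*+\Delta\}$. By convexity, in every norm,
$$\operatorname{diam}K(\alpha\Delta)\le\alpha\operatorname{diam}K(\Delta)\qquad(\alpha\ge1).\tag{1}$$

Let $g:\mathbb R\to\mathbb R$ be $C^2$ with $g''>0$. We use the following terms.

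- $g$ is *$\sigma$-stable* if $g''(u)\le e^{|u-v|/\sigma}g''(v)$ for all $u,v$.
- $g$ is *$(a,\kappa)$-conditioned* if $0<a\le g''\le\kappa a$ everywhere.
- $g^{[s]}(u)=\frac12(g(u+s)+g(u-s))$. This is jointly convex in $(u,s)$ and nondecreasing in $s\ge0$.
- The *quadratic extension* of $g$ outside an interval replaces $g$, beyond each endpoint, by its second-order Taylor polynomial at that endpoint. This preserves $\sigma$-stability.

By rescaling, we assume $M=1$ and $R\ge1$ throughout the proof of Theorem 1.

### 2.1 Normalization

**Lemma 4.** Put $\Delta_0=2\Gamma$. To prove Theorem 1, it suffices to find $x\in K(\varepsilon/2)$ under the following assumptions.

- **(N1)** Each $f_i$ is $1$-stable and $(a_i,\kappa)$-conditioned, for known $a_i$ and $\kappa$. Both $\kappa$ and $\Delta_0/\min_i a_i$ are at most $N^{O(1)}$.
- **(N2)** $0\in K(\Delta_0)\subseteq[-B,B]^m$, for a known $B$ with $1\le B=O(R\log N)$.

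*Proof.* Let $\eta=\varepsilon/(4m)$, and add $\eta\cosh(u/R)$ to every $f_i$. This increases $F$ everywhere, and by at most $\varepsilon/2$ on $[-R,R]^m$. So an $\varepsilon/2$-minimizer of the new $F$ solves the original task.

The new $f_i$ are $1$-stable with $f_i''\ge\eta/R^2$. The new $F$ has a minimizer $x^*$ on $L$, and $F(0)$ exceeds the old infimum by at most $\Delta_0$. Hence $0\in K(\Delta_0)$, and every $x\in K(\Delta_0)$ satisfies $\eta\sum_i\cosh(x_i/R)\le2\Delta_0$. This gives (N2) with $B=R\log(4\Delta_0/\eta)$.

Define
$$\phi_i(u)=f_i(u)-f_i(x_i^*)-f_i'(x_i^*)(u-x_i^*)\ge0.$$
For $x\in L$ we have $\sum_i\phi_i(x_i)=F(x)-F^*$. Let $I_i$ be the projection of $K(\Delta_0)$ onto coordinate $i$. It is an interval with $0\in I_i\subseteq[-B,B]$, and $\phi_i\le\Delta_0$ on it.

On a unit subinterval of $I_i$, the second difference of $\phi_i$ with step $1/2$ is at most $2\Delta_0$. So $f_i''\le8\Delta_0$ at some point of that subinterval. By stability, if $I_i$ has length at least $1$, then $f_i''\le8e\Delta_0\le22\Delta_0$ on all of $I_i$. We now define an interval $J_i\supseteq I_i$.

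- If $f_i''(0)>22\Delta_0$, then $I_i$ has length less than $1$. Take $J_i=[-1,1]$. On it, $f_i''$ is within a factor $e$ of $f_i''(0)$.
- Otherwise $f_i''\le60\Delta_0$ on $I_i\cup[-1,1]$. Take $J_i=\{u:|f_i'(u)-f_i'(0)|\le60\Delta_0B\}$, which contains $I_i\cup[-1,1]$. Every point of $J_i$ lies in a unit subinterval of $J_i$, over which $\int f_i''\le120\Delta_0B$. Hence $\eta/R^2\le f_i''\le120e\Delta_0B$ on $J_i$.

Replace each $f_i$ by its quadratic extension outside $J_i$. Then (N1) holds. The function $F$ is unchanged on the old set $K(\Delta_0)$. This set is a compact neighborhood of $x^*$ in $L$, and $F=F^*+\Delta_0$ on its boundary. By convexity, $x^*$ and $K(\Delta_0)$ are unchanged. ∎

### 2.2 Ball acceleration

**Lemma 5.** Let $G(x)=\sum_i g_i(x_i)$, where $g_i$ is $\sigma_i$-stable and $(a_i,\kappa)$-conditioned, and let $G^*=\min_L G$. Let $H$ be a positive diagonal matrix with
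$$|h_i|\le\sigma_i\|h\|_H\qquad\text{for all }h\in L\text{ and all }i.$$
Suppose that $\bar x\in L$ satisfies $G(\bar x)-G^*\le\Gamma_0$, and that $\{x\in L:G(x)\le G(\bar x)\}$ has $H$-diameter at most $D$, where $D\ge1$. For $0<\varepsilon_0\le\Gamma_0$, an $\varepsilon_0$-minimizer of $G$ on $L$ can be found deterministically with $O(D^{2/3}\ell^3)$ solves, where $\ell=\log(2\kappa D\Gamma_0/\varepsilon_0)$.

*Proof.* Let $x^*$ minimize $G$ on $L$. Replace $H$ by $H+\operatorname{diag}(a_i)/\Gamma_0$, and $D$ by $2D$. Every point $x$ of the sublevel set has $\sum_i a_i(x_i-x_i^*)^2\le2\Gamma_0$, so it is within distance $D$ of $x^*$ in the new norm. In this proof, norms, inner products and gradients refer to the Euclidean space $(L,\|\cdot\|_H)$. In this space $G$ is $\beta$-smooth, with $\beta=\kappa\Gamma_0$.

Let $x_0$ lie in the sublevel set, with $G(x_0)-G^*\le\gamma$ and $\varepsilon_0\le\gamma\le\Gamma_0$. It suffices to find, with $O(D^{2/3}\ell^2)$ solves, a point of the sublevel set with gap at most $\gamma/2$. Set
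$$\theta=D^{-2/3},\qquad\lambda=\theta\gamma,\qquad\tau=1/(200D).$$

*Local step.* Let $y\in L$ satisfy $\|y-x^*\|=O(D^2)$. We claim that $O(\ell^2)$ solves give $z\in L$ and $\Lambda\ge\lambda$ such that
$$\|z-y\|\le1,\qquad\|\nabla G(z)+\Lambda(z-y)\|\le\tau\Lambda,\qquad\text{and either }\Lambda=\lambda\text{ or }\|z-y\|\ge\tfrac13.\tag{2}$$

Form $G_y$ by extending each $g_i$ quadratically outside $[y_i-\sigma_i,y_i+\sigma_i]$. Then $G_y$ is $\beta$-smooth and has the same gradient as $G$ on the unit ball around $y$. Its Hessian is everywhere within a factor $e$ of its Hessian at $y$.

For $\Lambda=\lambda,2\lambda,4\lambda,\dots$, minimize $G_y+\frac\Lambda2\|\cdot-y\|^2$ on $L$ by gradient descent from $y$, preconditioned with $\operatorname{diag}(g_i''(y_i))+\Lambda H$. Each step is one solve, and multiplies the gap by at most $1-e^{-2}$. Since $\|\nabla G(y)\|=O(\beta D^2)$, after $O(\ell)$ steps we reach a point $z$ where the gradient has norm at most $\tau\Lambda$. By strong convexity, $z$ is within $\tau$ of the exact minimizer, which we write as $y+u_\Lambda$.

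Stop at the first $\Lambda$ with $\|z-y\|\le1$. Since $\|u_\Lambda\|\le\|\nabla G(y)\|/\Lambda$, only $O(\ell)$ values are tried. Monotonicity of $\nabla G_y$ gives $\langle2u_{2\Lambda}-u_\Lambda,\,u_\Lambda-u_{2\Lambda}\rangle\ge0$. By Cauchy–Schwarz, this implies $\|u_\Lambda\|\le2\|u_{2\Lambda}\|$. So if we stop at $\Lambda>\lambda$, then $\|z-y\|\ge(1-\tau)/2-\tau\ge1/3$. This proves the claim.

*Outer loop.* Put $v_0=x_0$, and run $\lceil38/\theta\rceil$ iterations. In iteration $k$, obtain $(z,\Lambda)$ from (2) at $y_k=(1-\theta)x_k+\theta v_k$, and set
$$\omega=\lambda/\Lambda,\qquad v_{k+1}=v_k+(z-y_k)/\theta,\qquad x_{k+1}=(1-\omega)x_k+\omega z.$$
Then $z=(1-\theta)x_k+\theta v_{k+1}$, so all iterates lie in the convex hull of the $v_j$. Since $\|v_{j+1}-v_j\|\le1/\theta$, they all lie within $O(D^2)$ of $x^*$, as the local step requires.

Let $e_k=G(x_k)-G^*$ and $\Phi_k=e_k+\frac{\lambda\theta^2}2\|v_k-x^*\|^2$. Since $\lambda\theta^2=\gamma/D^2$, we have $\Phi_0\le3\gamma/2$. If $\Phi_k\le3\gamma/2$, then $\|v_k-x^*\|\le2D$, and so $\theta\|v_{k+1}-x^*\|\le3D$. By convexity and (2),
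$$\begin{aligned}G(z)-G^*&\le(1-\theta)e_k+\theta\langle\nabla G(z),v_{k+1}-x^*\rangle\\&\le(1-\theta)e_k+\tfrac{\Lambda\theta^2}2\big(\|v_k-x^*\|^2-\|v_{k+1}-x^*\|^2\big)-\tfrac\Lambda2\|z-y_k\|^2+3D\tau\Lambda.\end{aligned}$$
Multiply by $\omega$, and use $e_{k+1}\le(1-\omega)e_k+\omega(G(z)-G^*)$. This gives
$$\Phi_{k+1}\le\Phi_k-\omega\theta e_k-\tfrac\lambda2\|z-y_k\|^2+\tfrac3{200}\lambda.$$

If $e_k>\gamma/2$, then by (2) one of the two subtracted terms is at least $\lambda/18$. So $\Phi$ drops by at least $\lambda/25=\theta\gamma/25$. Since $\Phi\ge0$, this cannot happen in all $\lceil38/\theta\rceil$ iterations. The best of the $x_k$ therefore has gap at most $\gamma/2$, and it lies in the sublevel set. ∎

## 3. Two operations on univariate functions

The first operation makes a loss stable at a larger scale. Fix $n=\lceil\log_2\kappa\rceil$ and $\ell_0=4(n+2)$.

**Lemma 6.** Let $f$ be $1$-stable and $(a,\kappa)$-conditioned, and let $s\ge0$. There is a function $\hat f$ that is $(1+s)/\ell_0$-stable and $(a,\kappa)$-conditioned, and satisfies
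$$f\le\hat f\le f^{[s]}.$$
Evaluating $\hat f$ and its first two derivatives takes $O(n+1)$ scalar operations.

*Proof.* If $s\le1$, take $\hat f=f$. Otherwise let $h=s/(n+2)$, and let $p_j\propto2^{-|j|}$ be a probability distribution on the integers $|j|\le n$.

Let $\mathsf B$ be the centered cubic B-spline. It is nonnegative, $C^2$, and supported on $[-2,2]$. It satisfies $\sum_l\mathsf B(t-l)=1$ and $\sum_l l\,\mathsf B(t-l)=t$. Its second derivative is the second difference of the hat function $\max(0,1-|t|)$. Define
$$\hat f(u)=\sum_{l\in\mathbb Z}\mathsf B(u/h-l)\sum_{|j|\le n}p_j\,f((l+j)h).$$
Thus $\hat f(u)=\mathbb Ef(u+\xi)$ for a random variable $\xi$ with mean zero and $|\xi|\le s$. Convexity gives $f\le\hat f\le f^{[s]}$.

The function $\hat f''$ is the piecewise linear interpolant of the values
$$\hat f''(lh)=c_l:=\sum_jp_j\delta_{l+j},\qquad\delta_l=\frac{f((l+1)h)-2f(lh)+f((l-1)h)}{h^2}\in[a,\kappa a].$$
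So $\hat f$ is $(a,\kappa)$-conditioned. Adjacent weights $p_j$ differ by a factor $2$, and $p_{\pm n}\le2^{-n}$. Hence
$$c_{l\pm1}\le2c_l+2^{-n}\kappa a\le3c_l.$$
It follows that $|\hat f'''|\le(2/h)\hat f''$ between grid points, so $\hat f$ is $h/2$-stable. Finally, $h/2\ge(1+s)/\ell_0$. ∎

The second operation optimizes the scale against a logarithmic reward.

**Lemma 7.** Let $\hat f$ be $\sigma$-stable and $(a,\kappa)$-conditioned. For $\mu>0$ and $b\ge\sigma$, define
$$g(u)=\min_{t\ge0}\big\{\hat f^{[t]}(u)-\mu\log(1+t/b)\big\}.$$
The minimizer $t=t(u)$ is unique, is $1$-Lipschitz in $u$, and satisfies $0<t\le\sqrt{\mu/a}$. Moreover,
$$\hat f'(u\pm t)=g'(u)\pm\frac\mu{b+t}.\tag{3}$$
The function $g$ is $\sigma/2$-stable and $(a,\kappa)$-conditioned.

*Proof.* The derivative of the objective in $t$ is
$$\tfrac12\big(\hat f'(u+t)-\hat f'(u-t)\big)-\mu/(b+t).$$
It is strictly increasing, negative at $0$, and at least $at-\mu/t$. So it has a unique zero $t(u)$, which lies in $(0,\sqrt{\mu/a}\,]$.

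Put $A_\pm=\frac12\hat f''(u\pm t)$ and $C=\mu/(b+t)^2$. By the implicit function theorem,
$$t'(u)=\frac{A_--A_+}{A_++A_-+C}\in[-1,1].$$
The chain rule gives $g'(u)=\frac12(\hat f'(u+t)+\hat f'(u-t))$, and (3) follows. Differentiating again,
$$g''(u)=A_++A_--\frac{(A_+-A_-)^2}{A_++A_-+C}=\min_{\vartheta\in\mathbb R}\big\{A_+(1+\vartheta)^2+A_-(1-\vartheta)^2+C\vartheta^2\big\}.$$
The expression in braces is always at least $a$, and it is at most $\kappa a$ at $\vartheta=0$. So $g$ is $(a,\kappa)$-conditioned.

When $u$ moves by $v$, each of $A_+,A_-,C$ changes by a factor of at most $e^{2|v|/\sigma}$. The same then holds for the minimum. ∎

## 4. Adapting the norm to a sublevel set

In this section $F$ satisfies (N1), and $0<\Delta\le2\Delta_0$. For $x\in L$ and $s\in\mathbb R_{\ge0}^m$, define
$$E(x,s)=\sum_if_i^{[s_i]}(x_i)-F^*.$$
This function is jointly convex and nondecreasing in $s$, and $E(x,0)=F(x)-F^*$.

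**Definition.** A *$(\Delta,D)$-frame* for $F$ is a triple $(x,s,H)$, with $x\in L$, $s\in\mathbb R^m_{\ge0}$ and $H$ positive diagonal, such that

- **(F1)** $E(x,s)\le\Delta$;
- **(F2)** $|h_i|\le(1+s_i)\|h\|_H$ for all $h\in L$ and all $i$;
- **(F3)** $K(\Delta)$ has $H$-diameter at most $D$.

All frames below have $1\le D\le N^{O(1)}$. The next lemma is the main step of the upper bound.

**Lemma 8.** Let $(x,s,H)$ be a $(\Delta,D)$-frame, and let $U\subseteq[m]$ be nonempty. With $\tilde O(D^{2/3})$ solves, one can deterministically compute $\tilde y\in L$ and $\tilde t\in\mathbb R_{\ge0}^m$ such that $E(\tilde y,\tilde t)\le5\Delta/16$ and
$$\sum_{i\in U}\frac{|z_i-z_i'|}{1+s_i+\tilde t_i}\le80|U|\qquad\text{for all }z,z'\in K(\Delta).\tag{4}$$

*Proof.* Put $c=1/16$, $b_i=1+s_i$ and $\mu=c\Delta/|U|$.

*Step 1: smoothing.* Let $\hat f_i$ be given by Lemma 6 with radius $cs_i$, and let $\hat F(z)=\sum_i\hat f_i(z_i)$. Each $\hat f_i$ is $\sigma_i$-stable, with $\sigma_i=cb_i/\ell_0\le b_i$. For $z\in L$, put $\bar z=(1-c)z+cx$. By joint convexity of $E$ and (F1),
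$$\hat F(\bar z)-F^*\le E(\bar z,cs)\le(1-c)(F(z)-F^*)+c\Delta.\tag{5}$$

*Step 2: the exact center.* For $i\in U$, let $g_i$ and $t_i(\cdot)$ be given by Lemma 7, applied to $\hat f_i$, $\mu$ and $b_i$. For $i\notin U$, put $g_i=\hat f_i$ and $t_i(\cdot)=0$. Let $y$ minimize $G=\sum_ig_i$ on $L$, and write $t_i=t_i(y_i)$. Put $w_i=\mu/(b_i+t_i)$ for $i\in U$, and $w_i=0$ otherwise.

We claim that, for every $i$ and every $v\in\mathbb R$,
$$\hat f_i(y_i+v)\ge\hat f_i^{[t_i]}(y_i)+g_i'(y_i)v+w_i(|v|-2t_i).\tag{6}$$
Consider the convex function $\psi(v)=\hat f_i(y_i+v)-g_i'(y_i)v$. It satisfies $\psi'(\pm t_i)=\pm w_i$, by (3) if $i\in U$ and trivially otherwise. So $\psi(t_i)$ and $\psi(-t_i)$ differ by at most $2w_it_i$. Their average is $\hat f_i^{[t_i]}(y_i)$, so each is at least $\hat f_i^{[t_i]}(y_i)-w_it_i$. The tangent to $\psi$ at $t_i$ now gives (6) for $v\ge0$, and the tangent at $-t_i$ gives it for $v\le0$.

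Let $S=\sum_i\hat f_i^{[t_i]}(y_i)$, so that $S\ge F(y)\ge F^*$. The vector $(g_i'(y_i))_i$ is orthogonal to $L$, and $\sum_iw_it_i\le\mu|U|=c\Delta$. Summing (6) therefore gives
$$\hat F(z)\ge S+\sum_iw_i|z_i-y_i|-2c\Delta\qquad\text{for all }z\in L.\tag{7}$$

Apply (7) at $\bar z$ and combine it with (5). Taking $z$ to be the minimizer of $F$ gives
$$S\le F^*+3c\Delta.\tag{8}$$
Taking any $z\in K(\Delta)$ gives $\sum_iw_i|\bar z_i-y_i|\le(1+2c)\Delta$. Since $\bar z-\bar z'=(1-c)(z-z')$, the triangle inequality yields
$$\sum_{i\in U}\frac{|z_i-z_i'|}{b_i+t_i}\le\frac{2(1+2c)\Delta}{(1-c)\mu}\le40|U|\qquad\text{for all }z,z'\in K(\Delta).\tag{9}$$

*Step 3: computing an approximate center.* Let $a_{\min}=\min_ia_i$ and $\ell_1=\log(1+\sqrt{\Delta/a_{\min}})$. We have $G(x)\le\hat F(x)\le F^*+\Delta$. The bound $t_i(\cdot)\le\sqrt{\mu/a_i}$ gives $G\ge F-\ell_1\Delta$ everywhere. Consequently,
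$$G(x)-G(y)\le(1+\ell_1)\Delta,\qquad\{z\in L:G(z)\le G(x)\}\subseteq K((1+\ell_1)\Delta).$$
By (1) and (F3), the last set has $H$-diameter at most $(1+\ell_1)D$.

Each $g_i$ is $\sigma_i/2$-stable and $(a_i,\kappa)$-conditioned. By (F2), Lemma 5 applies with the matrix $(2\ell_0/c)^2H$. With $\tilde O(D^{2/3})$ solves, it gives $\tilde y\in L$ such that
$$G(\tilde y)\le G(y)+\min\{c\Delta,\ a_{\min}/8\}.$$
Strong convexity implies $\|\tilde y-y\|_\infty\le1/2$.

Put $\tilde t_i=t_i(\tilde y_i)$. Then $|\tilde t_i-t_i|\le1/2$, so $(b_i+\tilde t_i)/(b_i+t_i)\in[1/2,3/2]$. Thus (9) implies (4). Finally,
$$\begin{aligned}F^*+E(\tilde y,\tilde t)&\le G(\tilde y)+\mu\sum_{i\in U}\log(1+\tilde t_i/b_i)\\&\le G(y)+\mu\sum_{i\in U}\log(1+t_i/b_i)+2c\Delta=S+2c\Delta.\end{aligned}$$
By (8), $E(\tilde y,\tilde t)\le5c\Delta$. ∎

**Proposition 9.** Suppose that $K(\Delta)$ has $\ell_\infty$-diameter at most $\rho$, where $1\le\rho\le N^{O(1)}$. Given a $(\Delta,D)$-frame, $\tilde O(D^{2/3})$ solves suffice to compute a $(\Delta,D_*)$-frame $(x',s',H')$ with $E(x',s')\le\Delta/2$. Here

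- (a) $D_*=O(\sqrt{m\rho})$, deterministically; or
- (b) $D_*=O(\sqrt{d\rho}\,\log^{3/2}(2m))$, with probability at least $1-\delta$.

In particular, $D_*$ does not depend on $D$.

*Proof.* Let $(x,s,H)$ be the given frame. We maintain a set $U$, initially $[m]$, and run rounds $j=1,2,\dots$ until $U$ is empty.

In round $j$, apply Lemma 8 to the given frame and the current $U$. Call the output $(y^j,t^j)$, and put $r_i^j=1+s_i+t_i^j$. Each term of (4) is at most $\rho$, so
$$\sum_{i\in U}\Big(\frac{z_i-z_i'}{r_i^j}\Big)^2\le80|U|\rho\qquad\text{for all }z,z'\in K(\Delta).\tag{10}$$
We then choose a positive diagonal matrix $H_j$, and remove from $U$ some indices $i$ that satisfy
$$|h_i|\le r_i^j\|h\|_{H_j}\qquad\text{for all }h\in L.\tag{11}$$

*Case (a).* Take $H_1=\operatorname{diag}((r_i^1)^{-2})$. Every index satisfies (11), so one round suffices. By (10), the squared $H_1$-diameter of $K(\Delta)$ is at most $80m\rho$.

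*Case (b).* Take
$$(H_j)_{ii}=\frac{8d}{|U|}\cdot\frac{\mathbf 1[i\in U]}{(r_i^j)^2}+\frac1{m\rho^2}.$$
By (10), the squared $H_j$-diameter of $K(\Delta)$ is at most $640d\rho+1$.

The matrix $P=H_j^{1/2}\Pi_{H_j}H_j^{-1/2}$ is the orthogonal projection onto $H_j^{1/2}L$. Its diagonal entries $\tau_i$ satisfy
$$\sum_i\tau_i\le d,\qquad (H_j)_{ii}h_i^2\le\tau_i\|h\|_{H_j}^2\quad\text{for all }h\in L.$$
We estimate them by random projection, as in [SS]. For a standard Gaussian vector $\xi$, computing $P\xi$ takes one solve, and $(P\xi)_i$ is Gaussian with mean $0$ and variance $\tau_i$. Average $(P\xi)_i^2$ over $O(\log(2m/\delta))$ independent vectors. By the chi-squared tail bound, with probability at least $1-\delta/\log_2(2m)$, all the averages $\tilde\tau_i$ lie in $[\tau_i/2,2\tau_i]$.

Remove from $U$ every $i$ with $\tilde\tau_i\le4d/|U|$. A removed index has $\tau_i\le8d/|U|$, so it satisfies (11). A retained index has $\tau_i>2d/|U|$, so fewer than half of the indices are retained. With probability at least $1-\delta$, all estimates are accurate and there are at most $\log_2(2m)$ rounds.

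*The new frame.* In either case, let $J$ be the number of rounds, and set
$$(x',s')=\frac14(x,s)+\frac3{4J}\sum_{j=1}^J(y^j,t^j),\qquad H'=16J^2\sum_{j=1}^JH_j.$$
By convexity, $E(x',s')\le\frac14\Delta+\frac34\cdot\frac5{16}\Delta<\Delta/2$.

If $i$ was removed in round $j$, then $r_i^j\le4J(1+s_i')$. So (11) gives $|h_i|\le(1+s_i')\|h\|_{H'}$, which is (F2). Adding the bounds on the squared diameters gives (F3). ∎

## 5. Proofs of the upper bounds

### Proof of Theorem 1

Assume (N1) and (N2). For $\lambda>0$, let $F_\lambda(x)=F(x)+\frac\lambda2\|x\|_2^2$, and define $F_\lambda^*$, $K_\lambda$ and $E_\lambda$ accordingly. Each $F_\lambda$ satisfies (N1), with $a_i+\lambda$ in place of $a_i$. Also,
$$F^*\le F_{\lambda/2}^*\le F_\lambda^*\le F(0)\le F^*+\Delta_0.\tag{12}$$

Put $\Delta_1=2\Delta_0$. For $\Delta\le\Delta_1$, (12) gives $K_\lambda(\Delta)\subseteq K(3\Delta_0)$. By (1) and (N2), Proposition 9 therefore applies to every $F_\lambda$ with $\rho=6B=O(R\log N)$. Fix the corresponding $D_*\ge1$.

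*Stage 1: decrease $\lambda$.* Start with $\lambda=2\Delta_1$. By strong convexity and (12), $(0,0,I)$ is a $(\Delta_1,2)$-frame for $F_\lambda$.

Suppose we have a $(\Delta_1,2D_*)$-frame for $F_\lambda$. Proposition 9 turns it into a $(\Delta_1,D_*)$-frame with $E_\lambda\le\Delta_0$. We check that the result is a $(\Delta_1,2D_*)$-frame for $F_{\lambda/2}$.

Condition (F2) does not involve the function. Condition (F1) holds because $E_{\lambda/2}\le E_\lambda+\Delta_0$, by (12). For (F3), let $z\in K_{\lambda/2}(\Delta_1)$. By convexity of $F$ and (12),
$$F_\lambda(z/2)\le\tfrac12F(z)+\tfrac12F(0)+\tfrac\lambda8\|z\|_2^2=\tfrac12F_{\lambda/2}(z)+\tfrac12F(0)\le F_\lambda^*+\Delta_1.$$
Hence $K_{\lambda/2}(\Delta_1)\subseteq2K_\lambda(\Delta_1)$, which gives (F3).

Halve $\lambda$ in this way until $\lambda\le\varepsilon/(2mB^2)$. By (N2), we then have $F_\lambda^*\le F^*+\varepsilon/4$.

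*Stage 2: decrease $\Delta$.* Now keep $\lambda$ fixed. The output of Proposition 9 at level $\Delta$ is also a $(\Delta/2,D_*)$-frame. Starting from $\Delta_1$, repeat until we have a frame $(x,s,H)$ at a level $\Delta\le\varepsilon/4$. Then
$$F(x)\le F_\lambda(x)\le F_\lambda^*+E_\lambda(x,s)\le F^*+\varepsilon/2.$$

The two stages make $O(\log N)$ calls to Proposition 9, each costing $\tilde O(D_*^{2/3})$ solves. The total is $\tilde O((mR)^{1/3})$ in case (a), and $\tilde O((dR)^{1/3})$ in case (b). In case (b), we divide $\delta$ by the number of calls and abort if this budget is exceeded. Undoing the scaling replaces $R$ by $MR$. ∎

### Proof of Corollary 2

Let $\mathrm{OPT}=\min_{r\in b+L}\|r\|_\infty$. One solve gives the least-squares residual $r\in b+L$, which satisfies $\|r\|_\infty\le\sqrt m\,\mathrm{OPT}$. We maintain $r\in b+L$ and a number $\gamma$ with $\|r\|_\infty\le\mathrm{OPT}+\gamma$, starting from $\gamma=\|r\|_\infty$.

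If $\gamma\le\varepsilon\|r\|_\infty/2$, then $\|r\|_\infty\le(1+\varepsilon)\mathrm{OPT}$ and we stop. Otherwise put $\nu=\gamma/(2\log(4m))$, and apply Theorem 1 with
$$f_i(u)=\cosh\frac{r_i+u}\nu,\qquad M=\frac1\nu,\qquad R=\frac{4\gamma}\varepsilon,\qquad\Gamma=me^{\|r\|_\infty/\nu},$$
and with additive accuracy $\varepsilon'=e^{(\|r\|_\infty-\gamma)/\nu}\le e^{\mathrm{OPT}/\nu}$. Here $MR=8\log(4m)/\varepsilon$ and $\Gamma/\varepsilon'=16m^3$.

An optimal residual is within $\ell_\infty$-distance $2\|r\|_\infty\le R$ of $r$. So the output $x$ satisfies
$$\tfrac12e^{\|r+x\|_\infty/\nu}\le F(x)\le(m+1)e^{\mathrm{OPT}/\nu}.$$
Hence $\|r+x\|_\infty\le\mathrm{OPT}+\gamma/2$. Replace $(r,\gamma)$ by $(r+x,\gamma/2)$. The process stops after $O(\log(2m/\varepsilon))$ steps. ∎

## 6. The lower bound

The notation in this section is independent of Sections 2–5. The symbol $\perp$ refers to the standard inner product.

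The answer $x$ to a query $(W,z)$ is characterized by $x\in L$ and $W(z-x)\perp L$. The adversary maintains a subspace $X$ containing all its answers $x$, and a subspace $Y$ containing all the vectors $W(z-x)$. Every $L$ with $X\subseteq L\subseteq Y^\perp$ is then consistent with the answers.

Call $(X,Y,p,q)$ a *position* if the subspaces $X,Y$ and the vectors $p,q\in\mathbb R^m$ satisfy
$$X\perp Y,\qquad p\perp Y,\qquad q\perp X,\qquad\langle p,q\rangle=m.$$
We will keep $p$ and $q$ entrywise positive. The algorithm then cannot tell whether $L$ contains a positive vector.

### 6.1 Answering one query

**Lemma 10.** Let $(X,Y,p,q)$ be a position and $(W,z)$ a query. Put
$$Z=X+W^{-1}Y+\operatorname{span}\{p,\,W^{-1}q,\,z\}.$$
Suppose that $u,w\in\mathbb R^m$ have disjoint supports and satisfy
$$u\perp WZ,\qquad w\perp Z,\qquad\|u\|_W\|w\|_{W^{-1}}\ge2m.$$
Then there are a position $(X',Y',p+u,q+w)$ and a vector $x\in X'$ with $W(z-x)\in Y'$. Moreover, $X'\supseteq X$ and $Y'\supseteq Y$, and each dimension grows by at most one.

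*Proof.* Put $\bar w=W^{-1}w$. The vectors $u$ and $\bar w$ are $W$-orthogonal to each other and to $Z$. In particular, both are orthogonal to $Y$ and to $q$ in the standard inner product.

Let $\beta=m/\|\bar w\|_W^2$. Since $\|u\|_W\|\bar w\|_W\ge2m$, there is $\gamma\in(0,1)$ with
$$\gamma(1-\gamma)\|u\|_W^2=\beta^2\|\bar w\|_W^2.\tag{13}$$
Put $v=p+\gamma u-\beta\bar w$ and $X'=X+\mathbb Rv$. Let $x$ be the $W$-orthogonal projection of $z$ onto $X'$. Put $y=W(z-x)$ and $Y'=Y+\mathbb Ry$. We check the four conditions for a position.

1. We have $v\perp Y$ and $y\perp X'$. So $X'\perp Y'$.
2. We have $p+u\perp Y$. The vector $p+u-v=(1-\gamma)u+\beta\bar w$ is $W$-orthogonal to $Z$, and by (13) also to $v$. So it is $W$-orthogonal to $z-x$, which means that $p+u-v\perp y$. Since $v\perp y$, we get $p+u\perp Y'$.
3. We have $q+w\perp X$, and $\langle q+w,v\rangle=m-\beta\|\bar w\|_W^2=0$. So $q+w\perp X'$.
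4. We have $\langle u,q\rangle=\langle p,w\rangle=\langle u,w\rangle=0$. So $\langle p+u,q+w\rangle=m$. ∎

### 6.2 Keeping the vectors positive

The increments $u$ and $w$ will be positive spikes plus small corrections. The next lemma supplies the corrections. It is a form of the coherence-reducing reweighting of [CL+]. Let $\mathbf e_i$ denote the $i$-th standard basis vector.

**Lemma 11.** Let $V\subseteq\mathbb R^m$ be a subspace of dimension at most $r$, let $A\subseteq[m]$, and let $\alpha>0$. For all but at most $r/\alpha$ indices $i\in A$, there is a vector $c^i$ supported on $A$ with
$$\mathbf e_i-c^i\perp V,\qquad\|c^i\|_\infty\le\alpha,\qquad\|c^i\|_2^2\le\alpha.$$

*Proof.* Let $v_j\in\mathbb R^r$ be the rows of a matrix whose columns span $V$. For $\eta>0$, minimize
$$\log\det Q+\alpha\sum_{j\in A}\theta_j,\qquad Q=\eta I+\sum_{j\in A}e^{-\theta_j}v_jv_j^\top,$$
over $\theta\in[0,\infty)^A$. A minimizer exists because $\log\det Q\ge r\log\eta$.

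At a minimizer, the numbers $\tau_j=e^{-\theta_j}v_j^\top Q^{-1}v_j$ satisfy $\tau_j\le\alpha$, with equality when $\theta_j>0$. Since $\sum_j\tau_j\le r$, at most $r/\alpha$ indices have $\theta_j>0$.

For each $i$ with $\theta_i=0$, put $c_j^i=e^{-\theta_j}v_j^\top Q^{-1}v_i$ for $j\in A$. Cauchy–Schwarz gives $|c_j^i|\le\sqrt{\tau_i\tau_j}\le\alpha$. Also,
$$\|c^i\|_2^2\le v_i^\top Q^{-1}(Q-\eta I)Q^{-1}v_i\le\alpha,\qquad\Big\|v_i-\sum_jc_j^iv_j\Big\|_2^2=\|\eta Q^{-1}v_i\|_2^2\le\eta\alpha.$$
Let $\eta\to0$ along a sequence on which the exceptional set is constant and the vectors $c^i$ converge. In the limit $v_i=\sum_j c^i_jv_j$, which says that $\mathbf e_i-c^i\perp V$. ∎

**Proposition 12.** Let $1\le\rho\le\sqrt m$, and consider a deterministic algorithm that makes at most $T\le(m\rho)^{1/3}/256$ solves. There are a subspace $X$ of dimension at most $T$, a vector $p\in[\frac12,3\rho]^m$, and an entrywise positive vector $q\perp X$, such that the algorithm receives the same answers on $L_0=X$ and on $L_1=X+\mathbb Rp$.

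*Proof.* Start from the position $X=Y=\{0\}$, $p=q=\mathbf 1$. We may assume $T\ge1$. Set
$$k=\big\lceil(16m^2/\rho^4)^{1/3}\big\rceil,\qquad\sigma=k\rho,\qquad\alpha=\frac1{4\sigma}.$$
Since $\rho\le\sqrt m$, we have $\sigma\le4(m^2/\rho)^{1/3}$. Hence $m\ge64\sigma T$.

After $t$ queries, we maintain a position with $\dim X,\dim Y\le t$, together with decompositions
$$p=\mathbf 1+p^\sharp+\xi,\qquad q=\mathbf 1+q^\sharp+\zeta$$
that satisfy the following invariants:

- $p^\sharp\in\{0,\rho\}^m$ has $kt$ nonzero entries, and $q^\sharp\in\{0,\sigma\}^m$ has $t$ nonzero entries.
- $\|\xi\|_\infty,\|\zeta\|_\infty\le1/2$.
- $\|\xi\|_2^2,\|\zeta\|_2^2\le\frac34\sigma t$.

Suppose that $t<T$ and that the next query is $(W,z)$. Define $Z$ as in Lemma 10.

*Choosing the supports.* Call $i$ *free* if $p_i^\sharp=q_i^\sharp=0$ and $|\xi_i|,|\zeta_i|\le1/4$. By the invariants, at most $(k+1)t+24\sigma t\le26\sigma T$ indices are not free. So at least $38\sigma T$ indices are free.

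Sort the free indices by $W_{ii}$, and split them into a heavier half $A_+$ and a lighter half $A_-$. Each half has at least $18\sigma T$ elements.

*Choosing the increments.* Apply Lemma 11 to $A_+$ with $V=WZ+\mathbb R\xi$, and to $A_-$ with $V=Z+\mathbb R\zeta$. Both subspaces have dimension at most $2t+4\le4T$, so each application has at most $16\sigma T$ exceptional indices. Choose a set $S\subseteq A_+$ of $k$ nonexceptional indices, and one nonexceptional index $j\in A_-$. Put
$$u=\rho\sum_{i\in S}(\mathbf e_i-c^i)=\rho\mathbf 1_S+\xi^+,\qquad w=\sigma(\mathbf e_j-c^j)=\sigma\mathbf e_j+\zeta^+.$$
These equations define the corrections $\xi^+$ and $\zeta^+$. By the triangle inequality, each correction has $\ell_\infty$ norm at most $\sigma\alpha=1/4$, and squared $\ell_2$ norm at most $\sigma^2\alpha=\sigma/4$.

In particular, $u_i\ge3\rho/4$ for $i\in S$, and $w_j\ge3\sigma/4$. The vector $u$ is supported on $A_+$, and $w$ on $A_-$. Every weight on $A_+$ is at least every weight on $A_-$, so
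$$\|u\|_W\|w\|_{W^{-1}}\ge\|u\|_2\|w\|_2\ge\tfrac9{16}\rho^2k^{3/2}\ge2m.$$
Lemma 10 now provides an answer and a new position.

*Restoring the invariants.* Add $\rho\mathbf 1_S$ to $p^\sharp$ and $\sigma\mathbf e_j$ to $q^\sharp$. Add $\xi^+$ to $\xi$ and $\zeta^+$ to $\zeta$. Only free coordinates change, so the first two invariants persist.

Since $u\perp\xi$, we have $\langle\xi,\xi^+\rangle=-\rho\sum_{i\in S}\xi_i\le\sigma/4$. Therefore
$$\|\xi+\xi^+\|_2^2\le\|\xi\|_2^2+\sigma/2+\sigma/4.$$
The same computation, using $w\perp\zeta$, applies to $\zeta$. So the third invariant persists.

When the algorithm stops, $X\subseteq L_0\subseteq L_1\subseteq Y^\perp$. So both subspaces are consistent with every answer. The invariants give $q_i\ge1/2$ and $1/2\le p_i\le\rho+3/2\le3\rho$ for all $i$. ∎

### 6.3 Proof of Theorem 3

In each part we choose $\rho\in[1,\sqrt m]$, and suppose that a correct algorithm always makes at most $(m\rho)^{1/3}/256$ solves. By Proposition 12, it returns the same point $x$ on $L_0$ and on $L_1$. Feasibility for $L_0$ forces $\langle q,x\rangle=0$, so some coordinate of $x$ is nonpositive. We show that such a point is not a valid output for $L_1$.

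**(a)** By scaling, take $M=1$. Put $\ell=\log(8m)$ and $\rho=\min\{R/(8\ell),\sqrt m\}$. Let every loss be the $1$-q.s.c. function
$$f(u)=e^{-u}+e^{u-R+\ell}.$$
Take $\Gamma=2m$ and $\varepsilon=1/2$. We have $F>0$ and $F(0)\le2m$. Every point $z$ with $F(z)\le2m$ lies in $[-R,R]^m$.

The output has a nonpositive coordinate, so $F(x)>1$. On the other hand, the point $2\ell p\in L_1$ has all its coordinates in $[\ell,6\ell\rho]\subseteq[\ell,R-2\ell]$. Hence $F(2\ell p)\le2me^{-\ell}=1/4$, and $x$ is not $\varepsilon$-optimal for $L_1$.

**(b)** Take $b=\mathbf 1$ and $\rho=\min\{1/(6\varepsilon),\sqrt m\}$. The output has $\|b-x\|_\infty\ge1$. The point $p/(3\rho)\in L_1$ has residual at most $1-1/(6\rho)\le1-\varepsilon$. Since $(1+\varepsilon)(1-\varepsilon)<1$, the output is not a $(1+\varepsilon)$-approximation for $L_1$. ∎

**Remark.** The subspaces in Proposition 12 have dimension at most $T+1$. Take $MR=8\log(8m)$, $T=\lfloor m^{1/3}/256\rfloor$ and $d=T+1$. Deterministic algorithms then need at least $d$ solves, while Theorem 1(b) uses $\tilde O(d^{1/3})$. So in this model, randomization is necessary for replacing $m$ by $d$. Whether $(dMR)^{1/3}$ is optimal for randomized algorithms when $MR\le\sqrt d$ remains open.
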